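# A saturation theorem for Pieri–Chevalley and Littlewood–Richardson coefficients

Claude

*Autonomous unpublished manuscript*

Throughout, $G$ is a simple, simply connected algebraic group over $\mathbb C$, with maximal torus $T$, Borel subgroup $B\supseteq T$, Weyl group $W$, root lattice $Q$ and flag variety $\mathcal B=G/B$. Let $\rho$ be the half sum of the positive roots, and write the highest root as
$$\theta=a_1\alpha_1+\cdots+a_\ell\alpha_\ell .$$
For a weight $\lambda$ put $\mathcal L_\lambda=G\times_B\mathbb C_{-\lambda}$. If $\lambda$ is dominant, this is the pullback of $\mathcal O(1)$ under $\mathcal B\to G/P_\lambda\subseteq\mathbb P(V_\lambda)$, where $V_\lambda$ is the irreducible module of highest weight $\lambda$.

Write $x\xrightarrow{w}x'$ if the pair of flags $(x,x')$ lies in the closure of the $G$-orbit of $(B,wB)$. Elements $w_1,\dots,w_r\in W$ define a twisted product of Schubert varieties
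$$X=\{(x_0,\dots,x_r)\in\mathcal B^{r+1}\mid x_0\xrightarrow{w_1}x_1\xrightarrow{w_2}\cdots\xrightarrow{w_r}x_r\},$$
which is irreducible, normal and projective. For a sequence $\boldsymbol\lambda=(\lambda_0,\dots,\lambda_r)$ of dominant weights let
$$L=(\mathcal L_{\lambda_0}\boxtimes\cdots\boxtimes\mathcal L_{\lambda_r})|_X\qquad\text{and}\qquad m(\boldsymbol\lambda)=\dim H^0(X,L)^G .$$
If every $w_j$ is the longest element $w_0$, then $m(\boldsymbol\lambda)=\dim(V_{\lambda_0}\otimes\cdots\otimes V_{\lambda_r})^G$. Other choices give the weight multiplicities of Demazure modules, and the partial sums of coefficients in the Pieri–Chevalley formula of Pittie and Ram [PR].

Our main result concerns the vanishing of these numbers. If $\sum\lambda_j\in Q$ and $m(N\boldsymbol\lambda)\ne0$ for some $N\geq 1$, then $m(a_i\boldsymbol\lambda)\neq0$ for one of the coefficients $a_i$. In particular one can always take $N\le 6$. For twisted products the result is optimal for every $G$.

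The formulas of [Li] and [PR] express such multiplicities as numbers of paths, but they do not show when there are no paths. For tensor products, the condition that $m(N\boldsymbol\lambda)\ne0$ for some $N$ is a system of linear inequalities given by Schubert calculus (see [BK1]). The saturation problem is to control $N$. Knutson and Tao [KT] proved that $N=1$ suffices in type $A$. Kapovich and Millson [KM1] used the path model to prove that $N=k^2$ suffices for every $G$, where $k=\operatorname{lcm}(a_1,\dots,a_\ell)$. This was lowered to $2$ for the symplectic, special orthogonal and odd spin groups and for $G_2$ [BK2, Sa, HS, KM2], and to $1$ for some even spin groups of small rank [KKM, Ki].

We replace $k^2$ by $k$, by one argument for all types. For $F_4$, $E_7$ and $E_8$, the best earlier factors known to us are $144$, $144$ and $3600$; we show that one of $3,4$ works in the first two cases and one of $4,5,6$ in the third. The bound follows from a theorem without constants, which contains a conjecture of Kumar [Ku1]: if $L$ descends to a nonempty geometric invariant theory quotient, then it has a nonzero invariant section. We do not prove the conjecture of Kapovich and Millson that $N=1$ suffices for tensor products in all simply laced types. Our examples show that its analogue for twisted products is false.

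The proof closes the chain of flags into a loop. The quotient of the space of loops carries a logarithmic volume form, and a vanishing theorem lifts sections from a point where this form has its deepest pole. The role of such forms on configurations of flags is known from [GS] and [Ma]. The loop spaces are close relatives of the brick manifolds of [Es], and the Lemma below is modelled on the computation for torus quotients in [Ku2].

Assume from now on that $m(N\boldsymbol\lambda)\neq0$ for some $N\ge1$. Let
$$X\longrightarrow\bar X\longrightarrow\prod_jG/P_{\lambda_j}$$
be the Stein factorization. Then $\bar X$ is normal, $L$ is the pullback of an ample line bundle $\bar L$ on $\bar X$, and $H^0(X,L^N)=H^0(\bar X,\bar L^N)$. For tensor products, $\bar X=\prod G/P_{\lambda_j}$. The semistable locus of $\bar L$ is not empty, and we let
$$p\colon\bar X^{ss}\longrightarrow M$$
be its quotient [MFK]. This is a normal projective variety.

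For $y\in M$ choose a point $x$ in the closed orbit of $p^{-1}(y)$. The stabilizer $G_x$ acts on the fibre $\bar L_x$ by a character. This character has finite order, because some power of $\bar L$ has an invariant section that is nonzero at $x$. Denote its order by $n(y)$. If $\bar L$ descends to $M$, then $n(y)=1$ for all $y$.

**Lemma.** *If $\sum\lambda_j\in Q$, then each $n(y)$ divides one of $a_1,\dots,a_\ell$.*

*Proof.* The centre of $G$ acts trivially on $L$, so we may work in the adjoint group. Every component of a linear algebraic group contains an element of finite order. Hence there is an element $h$ of finite order which fixes $x$ and acts on $\bar L_x$ by a root of unity of order $n(y)$. Let $A$ be the centre of the connected centralizer of $h$. It contains $h$, and it lies in every maximal torus that contains $h$.

Let $x'$ be the image of $x$ in $\prod G/P_{\lambda_j}$. The stabilizer of each coordinate of $x'$ is a parabolic subgroup containing $h$, so it contains a maximal torus through $h$. Therefore $A$ fixes $x'$ and acts on the fibre at $x'$, which is $\bar L_x$. Since $\bar X\to\prod G/P_{\lambda_j}$ is finite, the identity component $A^\circ$ fixes $x$, and so acts trivially on $\bar L_x$. Thus $n(y)$ divides $|A/A^\circ|$.

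Put $\alpha_0=-\theta$ and $a_0=1$. After conjugation, $h$ is the exponential of a point of the closed fundamental alcove. The root system of its connected centralizer then has a basis $\{\alpha_j\mid j\in J\}$, with $J$ a proper subset of $\{0,\dots,\ell\}$. The character group of $A$ is
$$Q\Big/\sum_{j\in J}\mathbb Z\alpha_j\;\cong\;\Big(\bigoplus_{i\notin J}\mathbb Z\Big)\Big/\mathbb Z\,(a_i)_{i\notin J}.$$
So $|A/A^\circ|=\gcd\{a_i\mid i\notin J\}$. ∎

We now construct the loops. Let $(i_1,\dots,i_l)$ be the concatenation of reduced words for $w_1,\dots,w_r$ and of five reduced words for $w_0$. Set
$$\tilde Z=\{(z_0,\dots,z_l)\in\mathcal B^{l+1}\mid z_{j-1}\xrightarrow{s_{i_j}}z_j\ \text{ for }1\le j\le l\},\qquad Z=\{z\in\tilde Z\mid z_l=z_0\}.$$
The variety $\tilde Z$ is a tower of $\mathbb P^1$-bundles over $\mathcal B$. Its divisors $D_j=\{z_{j-1}=z_j\}$ are smooth and cross normally. We regard $Z$ as a closed subscheme of $\mathcal B^l$, with coordinates $z_1,\dots,z_l$.

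The flags at the junctions of the reduced words define a map $Z\to X\times\mathcal B^4$. We call the last four of them the *free flags*. The map is an isomorphism over the open set where consecutive junction flags are exactly in the prescribed relative positions. Let $Z_0$ be the closure of the preimage of this open set. It is an irreducible component of $Z$, birational to $X\times\mathcal B^4$.

A sequence $\boldsymbol\mu=(\mu_1,\dots,\mu_l)$ of regular dominant weights defines an ample line bundle on $\mathcal B^l$. Let $U$ be the set of its semistable points in $Z_0$. We claim that $\boldsymbol\mu$ can be chosen so that

(i) $U$ is not empty;

(ii) every semistable point of $\mathcal B^l$ is stable;

(iii) the map $Z_0\to\bar X$ sends $U$ into $\bar X^{ss}$.

Suppose first that (ii) fails. Then some semistable point is fixed by a nontrivial subtorus of $T$. Only finitely many subtori occur as identity components of $T$-stabilizers in $\mathcal B^l$, and we fix a nonzero cocharacter $\tau$ in each nontrivial one. Semistability forces
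$$\sum_j\langle u_j\mu_j,\tau\rangle=0\tag{1}$$
for one of these $\tau$ and some $u_1,\dots,u_l\in W$. So (ii) holds when $\boldsymbol\mu$ avoids finitely many hyperplanes.

Next let $\Sigma$ be the set of sequences of dominant weights whose line bundle has a nonzero invariant section on $Z_0$. It is a semigroup, since $Z_0$ is irreducible. At a general point of $Z_0$, each $z_j$ is determined by two junction flags. Hence there are two free flags $z_e,z_{e'}$ for which $(z_j,z_e,z_{e'})\colon Z_0\to\mathcal B^3$ is dominant.If $\nu\in Q$ is dominant, then $0$ is a weight of $V_\nu$, and so $(V_\nu\otimes V_{c\rho}\otimes V_{c\rho})^G\ne0$ for all large $c$. Thus $\Sigma$ contains the sequence with $\nu,c\rho,c\rho$ in the places $j,e,e'$ and zeros elsewhere. Comparing with $\nu=0$, we see that $\Sigma$ spans the rational vector space of all sequences of weights. So $\Sigma$ is not contained in finitely many hyperplanes. Choose $\boldsymbol\mu'\in\Sigma$ with regular entries and off the hyperplanes (1).

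Let $\tilde{\boldsymbol\lambda}$ be the sequence whose line bundle is the pullback of $L$, and put $\boldsymbol\mu=\boldsymbol\mu'+t\tilde{\boldsymbol\lambda}$, where $t$ is large and $m(t\boldsymbol\lambda)\ne0$. Then $\boldsymbol\mu$ lies in $\Sigma$ and avoids the hyperplanes (1). This gives (i) and (ii).

For (iii), let $\Pi_{\boldsymbol\mu}(z)$ be the convex hull of the $T$-weights of a vector representing $z$ in $\bigotimes V_{\mu_j}$. By the Hilbert–Mumford criterion, $z$ is semistable if and only if $0\in\Pi_{\boldsymbol\mu}(gz)$ for all $g\in G$. Now $\Pi_{\boldsymbol\mu}=\Pi_{\boldsymbol\mu'}+t\,\Pi_{\tilde{\boldsymbol\lambda}}$, and only finitely many polytopes occur as $\Pi_{\boldsymbol\mu'}(z)$ or $\Pi_{\tilde{\boldsymbol\lambda}}(z)$. So, for large $t$, the relation $0\in\Pi_{\boldsymbol\mu}(z)$ implies $0\in\Pi_{\tilde{\boldsymbol\lambda}}(z)$. This proves the claim.

Fix such a $\boldsymbol\mu$. By (i) and (ii) there is a geometric quotient $Y=U/G$, which is an irreducible projective variety. By (iii) there is a commutative diagram
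$$\begin{array}{ccc}U&\longrightarrow&\bar X^{ss}\\ {\scriptstyle q}\big\downarrow&&\big\downarrow{\scriptstyle p}\\ Y&\xrightarrow{\ f\ }&M\end{array}$$
in which $f$ is surjective. Moreover
$$f_*\mathcal O_Y=\mathcal O_M.\tag{2}$$
Indeed, the ring $\bigoplus_N H^0(X,L^N)$ is normal. Its subring of invariants is integrally closed in it, because $G$ is connected. Hence $\mathbb C(M)$ is algebraically closed in $\mathbb C(X)$. It is then algebraically closed in the purely transcendental extension $\mathbb C(U)$, and so in $\mathbb C(Y)$.

The next result contains the geometry that we need. A *divisor over* $Y$ is a prime divisor on a normal projective variety mapping birationally onto $Y$, and its *centre* is its image in $Y$.

**Proposition.**

*(a) The variety $U$ is smooth, and $D=\sum_j D_j|_U$ is a reduced divisor with normal crossings. There is a $G$-invariant rational form of top degree on $U$ whose divisor is $-D$.*

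*(b) Some $G$-orbit in $U$ is a connected component of an intersection $U\cap\bigcap_{j\in J}D_j$.*

*(c) There is a nonzero rational form $\omega$ of top degree on $Y$ such that $\operatorname{ord}_E\omega\ge-1$ for every divisor $E$ over $Y$. Equality holds for a divisor $E_0$ whose centre is a point.*

*(d) Let $E$ be a prime divisor on $Y$ with $\operatorname{ord}_E\omega\neq-1$. Then $\operatorname{ord}_E\omega=0$, and $\operatorname{ord}_E$ is the restriction to $\mathbb C(Y)$ of the order of vanishing along a prime divisor of $U$.*

*Proof.* (a) Let $z\in Z$ be semistable. Let $\mathfrak b_j$ be the Borel subalgebra fixing $z_j$, and $\mathfrak n_j$ its nilradical. We first show that
$$\bigcap_j\mathfrak n_j=0.\tag{3}$$
Suppose that $e\neq0$ lies in this intersection. Embed $e$ as the raising operator of a subalgebra $\mathfrak{sl}_2$, and let $\tau$ be the corresponding cocharacter. A vector $v_j\in V_{\mu_j}$ representing $z_j$ is killed by $e$, so its $\tau$-weights are nonnegative. If its component of weight $0$ were nonzero, that component would be killed by $\mathfrak{sl}_2$ and would represent the flag $\lim_{t\to0}\tau(t)z_j$. This is impossible, since $\mu_j$ is regular and Borel subalgebras are solvable. Hence $\tau(t)\bigotimes v_j\to0$ as $t\to 0$, contrary to semistability. This proves (3). Taking orthogonal complements for the Killing form gives $\sum_j\mathfrak b_j=\operatorname{Lie}G$.

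Let $J=\{j\mid z\in D_j\}$, and consider the map
$$(z_0,z_l)\colon\ \bigcap_{j\in J}D_j\longrightarrow\mathcal B\times\mathcal B,$$
where the intersection is taken in $\tilde Z$. For any $j$, if $g$ fixes $z_j$, then $(z_0,\dots,z_j,gz_{j+1},\dots,gz_l)$ again lies in this intersection. Since the $\mathfrak b_j$ span $\operatorname{Lie}G$, the image of the differential at $z$ contains $0\oplus T_{z_l}\mathcal B$. So the map is transversal to the diagonal at $z$. It follows that $Z$ is smooth at $z$, and that the $D_j$ cut out a reduced divisor with normal crossings there. In particular $U$ is open in $Z$, and $Y$ is normal.

Write $\mathcal L^{(j)}_\nu$ for the pullback of $\mathcal L_\nu$ by $z_j$, and put $\alpha=\alpha_{i_j}$. The $j$th $\mathbb P^1$-bundle of the tower has relative canonical bundle $\mathcal L^{(j)}_{-\alpha}$. Also
$$\mathcal O(D_j)\cong\mathcal L^{(j-1)}_{\rho}\otimes\mathcal L^{(j)}_{\alpha-\rho},$$
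because both sides have degree $1$ on the fibres and restrict to $\mathcal L_\alpha^{(j-1)}$ on the section. Since the canonical bundle of $\mathcal B$ is $\mathcal L_{-2\rho}$, we recover the well-known formula
$$\mathcal O\Big(K_{\tilde Z}+\sum_jD_j\Big)\cong\mathcal L^{(0)}_{-\rho}\otimes\mathcal L^{(l)}_{-\rho}.$$
This isomorphism is equivariant, because $\tilde Z$ is complete and $G$ has no nontrivial characters. By transversality, the normal bundle of $U$ in $\tilde Z$ has determinant $\mathcal L^{(0)}_{2\rho}$. By adjunction, $\mathcal O(K_U+D)$ is equivariantly trivial. This proves (a).

Before proving the other parts we explain how forms descend. Let $C$ be a connected component of some $U\cap\bigcap_{j\in J}D_j$, where $J$ may be empty. It is smooth, closed in $U$ and $G$-stable. Let $D_C$ be the divisor cut out on $C$ by the other $D_j$. Taking residues gives an invariant top form on $C$ with divisor $-D_C$. Contract it with a nonzero element of $\bigwedge^{\dim G}\operatorname{Lie}G$. The stabilizers are finite, so the result is the pullback of a nonzero rational top form $\omega_C$ on the projective variety $C/G$.

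By Luna's theorem [Lu], each $z\in C$ lies on a smooth $G_z$-stable subvariety $S$ such that $G\times S\to C$ and $S/G_z\to C/G$ are étale. The pullback $\omega_S$ of $\omega_C$ to $S$ therefore has divisor $-D_C|_S$, and $D_C|_S$ is reduced with normal crossings.

Let $E$ be a divisor over $C/G$ whose centre contains the image of $z$. Its valuation extends to a divisorial valuation $E'$ with a centre on $S$. If $\epsilon$ is the ramification index, then
$$\operatorname{ord}_{E'}\omega_S+1=\epsilon\,(\operatorname{ord}_E\omega_C+1).\tag{4}$$
The left side is at least $0$, since logarithmic forms pull back to logarithmic forms. It is at least $1$ if $D_C$ is empty.

(b) Choose $C$ minimal, so that $D_C$ is empty. By (4), $\omega_C$ is a nonzero regular form of top degree on a resolution of $C/G$. A unirational smooth projective variety of positive dimension has no such form. So it suffices to show that $C$ is rational.

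Now $C$ is open in
$$Z_J^\circ=\{z\in Z\mid z_{j-1}=z_j\text{ exactly when }j\in J\}.$$
Following Deodhar [De], partition $Z_J^\circ$ according to the relative positions $u_j\in W$ of the pairs $(z_0,z_j)$. The condition that the loop closes is $u_l=1$.

Given $z_0,\dots,z_{j-1}$, the flag $z_j$ moves on a projective line. One point of this line has as its position the shorter of $u_{j-1}$ and $u_{j-1}s_{i_j}$, and all the other points have the longer. Each nonempty part is therefore built from $\mathcal B$ in $l$ steps. At each step one takes either a section of a $\mathbb P^1$-bundle or the complement of one or two sections. So the parts are irreducible and rational. One of them contains a dense open subset of $C$, and hence $C$ is rational.

(c) Take $C=U$ and $\omega=\omega_U$. The inequality follows from (4). Let $z$ lie on the orbit found in (b). On a slice $S$ at $z$, the form $\omega_S$ is a unit times $dt_1\wedge\dots\wedge dt_n/(t_1\cdots t_n)$ in suitable local coordinates. It therefore has a simple pole along the exceptional divisor of the blowup of $z$. The restriction of this valuation to $\mathbb C(Y)$ defines a divisor $E_0$ with centre $q(z)$. By (4), $\operatorname{ord}_{E_0}\omega=-1$.

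(d) Here $E'$ is a prime divisor on $S$. The right side of (4) is not $0$, so $E'$ is not a component of $D|_S$ and the left side is $1$. Hence $\epsilon=1$ and $\operatorname{ord}_E\omega=0$. The required divisor of $U$ is the closure of $G\cdot E'$. ∎

We shall use the following extension of Kollár's vanishing theorem, due to Ambro and Fujino [Am; Fu, Theorem 6.3(ii)]. Let $F\colon\tilde Y\to M$ be a morphism of projective varieties with $\tilde Y$ smooth. Let $\Delta$ be a $\mathbb Q$-divisor on $\tilde Y$ with simple normal crossing support and coefficients in $[0,1]$. Let $H$ be an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor on $M$. If $K_{\tilde Y}+\Delta+F^*H$ is integral, then
$$H^1\big(M,\;F_*\mathcal O(K_{\tilde Y}+\Delta+F^*H)\big)=0.\tag{5}$$

**Theorem.** *Suppose that some positive power of $L$ has a nonzero invariant section. Then there is a point $y\in M$ such that, for every positive multiple $N$ of $n(y)$, some invariant section of $\bar L^N$ on $\bar X$ vanishes nowhere on $p^{-1}(y)$. In particular, if $\bar L$ descends to $M$, then $H^0(X,L)^G\neq0$.*

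*Proof.* Let $y$ be the image under $f$ of the centre of $E_0$, and let $N$ be a positive multiple of $n(y)$. Then $\bar L^N$ has a nonzero invariant section on the closed orbit over $y$. Since $p$ is affine and $G$ is reductive, this extends to an invariant section $s$ over an affine neighbourhood $M'$ of $y$. The zero set of $s$ is closed and invariant, and it misses that orbit. After shrinking $M'$ we may assume that $s$ has no zeros on $p^{-1}(M')$. We shall multiply $s$ by a rational function on $M$ to remove its poles.

Choose $d$ so divisible that $\bar L^{dN}$ descends to an ample line bundle $\mathcal A$ on $M$ with
$$H^0(M,\mathcal A)=H^0(\bar X,\bar L^{dN})^G .$$
Then $s^d$ is a rational section of $\mathcal A$. Put $H=\frac1d\operatorname{div}(s^d)$. This is an ample $\mathbb Q$-Cartier $\mathbb Q$-divisor whose support misses $M'$.

Take a projective resolution $\tilde Y\to Y$ on which $E_0$ appears, and let $F\colon\tilde Y\to M$ be the induced map. We may assume that the supports of $\operatorname{div}\omega$ and $F^*H$ together have simple normal crossings. Write
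$$K_{\tilde Y}=\operatorname{div}\omega=\sum_E b_E\,E,\qquad F^*H=\sum_E h_E\,E .$$
By part (c) of the Proposition, $b_E\geq-1$ for all $E$ and $b_{E_0}=-1$. Also $h_{E_0}=0$, since $F(E_0)=\{y\}$. Define an integral divisor
$$\Gamma=\sum_{b_E=-1}\lfloor h_E\rfloor\,E\;+\sum_{b_E\ge0}\big(b_E+\lceil h_E\rceil\big)\,E ,$$
and put $\Delta=\Gamma-E_0-K_{\tilde Y}-F^*H$. The coefficient of $E$ in $\Delta$ is
$$\begin{cases}0,&\text{if }E=E_0,\\ 1+\lfloor h_E\rfloor-h_E,&\text{if }b_E=-1\text{ and }E\ne E_0,\\ \lceil h_E\rceil-h_E,&\text{if }b_E\ge0.\end{cases}$$
All of these lie in $[0,1]$, so (5) gives $H^1(M,F_*\mathcal O(\Gamma-E_0))=0$. Hence $H^0(\tilde Y,\mathcal O(\Gamma))$ maps onto the sections of the quotient sheaf
$$\mathcal Q=F_*\mathcal O(\Gamma)\big/F_*\mathcal O(\Gamma-E_0),$$
which is supported at $y$.

Over $M'$ the divisor $\Gamma$ is effective, so the constant function $1$ defines a section of $\mathcal Q$. Lift it to a rational function $g$ with $\operatorname{div}g+\Gamma\ge0$. Since $E_0$ does not occur in $\Gamma$, the function $g-1$ vanishes along $E_0$.

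Now let $E$ be a prime divisor on $Y$ itself. If $b_E=-1$, its coefficient in $\Gamma$ is at most $h_E$. Otherwise part (d) of the Proposition shows that $b_E=0$, and that $h_E$ is the order of $s$ along a prime divisor of $U$. In that case $h_E$ is an integer, and the coefficient equals $h_E$. Thus
$$\operatorname{div}g+f^*H\ge0\qquad\text{on }Y .$$

By (2), $g$ is a regular function on $M'$ with $g(y)=1$, and $(gs)^d\in H^0(M,\mathcal A)$. So $gs$ is an invariant rational section of $\bar L^N$ whose $d$th power is regular on all of $\bar X$. As $\bar X$ is normal, $gs$ is regular. It has no zeros on $p^{-1}(y)$. ∎

It remains to relate the numbers $m(\boldsymbol\lambda)$ to weight spaces and paths. Suppose that the fibre
$$R=\{x\in X\mid x_0=B,\ x_r=w_0B\}$$
is not empty. Then $G\times_TR$ is the open subset of $X$ where $x_0$ and $x_r$ are opposite. Its complement is the zero set of an invariant section of the bundle $\mathcal L_\rho\boxtimes\mathcal L_\rho$ on these two flags.

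Let $L'$ be the line bundle on $R$ given by $\lambda_1,\dots,\lambda_{r-1}$. For a weight $\mu$ set $\lambda_0=c\rho-\mu$ and $\lambda_r=c\rho$, with $c$ large enough that both are dominant. Restriction to $G\times_TR$ gives
$$m(N\boldsymbol\lambda)\le\dim\big(H^0(R,L'^N)^*\big)_{N\mu}.\tag{6}$$
For fixed $N$, equality holds when $c$ is large, since any section on the open set extends after multiplication by a power of the invariant section.

Take $r=2$, $w_1=w$, $w_2=v^{-1}w_0$ with $v\le w$, and $\lambda_1=\lambda$. Then $R$ is the intersection of the Schubert variety of $w$ with the opposite Schubert variety of $v$. As in [PR], let $\mathcal T^\lambda_{\le w}$ be the set of Littelmann paths of shape $\lambda$ with initial direction at most $w$, and let $v(\eta,w)$ be the final direction of $\eta$ with respect to $w$. The Pieri–Chevalley formula and the vanishing of higher cohomology on $R$ (see [LL]) show that $\dim(H^0(R,\mathcal L_\lambda)^*)_\mu$ equals
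$$c_{v,w}(\lambda,\mu)=\#\{\eta\in\mathcal T^\lambda_{\le w}\mid \eta(1)=\mu,\ v(\eta,w)\ge v\}.\tag{7}$$

**Corollary.**

*(a) If $\sum\lambda_j\in Q$ and $m(N\boldsymbol\lambda)\ne0$ for some $N\geq1$, then $m(a_i\boldsymbol\lambda)\ne0$ for some $i$. Consequently $m(k\boldsymbol\lambda)\neq0$ for $k=\operatorname{lcm}(a_1,\dots,a_\ell)$.*

*(b) Let $\lambda,\mu,\nu$ be dominant weights with $\lambda+\mu+\nu\in Q$. If $(V_{N\lambda}\otimes V_{N\mu}\otimes V_{N\nu})^G\ne0$ for some $N\ge1$, then this holds for one of the following values of $N$.*

| type | $A_\ell$ | $B_\ell,\ C_\ell,\ D_\ell$ | $G_2,\ E_6$ | $F_4,\ E_7$ | $E_8$ |
|---|---|---|---|---|---|
| $N$ | $1$ | $2$ | $2,\ 3$ | $3,\ 4$ | $4,\ 5,\ 6$ |

*(c) If $\lambda-\mu\in Q$ and $c_{v,w}(N\lambda,N\mu)\neq0$ for some $N\ge1$, then $c_{v,w}(a_i\lambda,a_i\mu)\ne0$ for some $i$.*

*(d) For every $G$ and every $i$ there are a twisted product $X$ and a sequence $\boldsymbol\lambda$ with $\sum\lambda_j\in Q$ such that $m(N\boldsymbol\lambda)\ne0$ exactly when $a_i$ divides $N$. Thus both assertions of (a) are optimal.*

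*Proof.* Part (a) follows from the Theorem and the Lemma. Part (b) is the case $X=\mathcal B^3$, since every $a_i$ divides one of the listed numbers. For (c), choose $c$ so that equality holds in (6) for the given $N$. Then apply (a), and use (6) again with $a_i$ in place of $N$.

For (d), let $\beta_1,\dots,\beta_\ell$ be the root $\theta$ together with the roots $\alpha_j$, $j\neq i$. They are linearly independent, and $\alpha_i$ has order $a_i$ modulo the lattice that they span. The letters of a reduced word for $w_0$ correspond bijectively to the positive roots. Double each letter that corresponds to one of the $\beta_j$, and let $w_1,\dots,w_r$ be the letters of the resulting word.

There is only one chain of a given reduced type from $B$ to $w_0B$, and it consists of $T$-fixed flags. So on $R$ only the $\ell$ flags between doubled letters can move, each on a $T$-stable line. Hence $R=(\mathbb P^1)^\ell$, and $T$ acts on the $j$th factor through $\beta_j$.

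Give each of these $\ell$ flags the weight $12\rho$, and give the other inner flags the weight $0$. For a certain $\mu_0\in Q$, the weights of $H^0(R,L'^N)^*$ are then
$$N\mu_0-\sum_jn_j\beta_j,\qquad n_j\in\mathbb Z,\quad 0\le n_j\le12N .$$
Put $\mu=\mu_0-6\sum_j\beta_j+\alpha_i$, an element of $Q$. The coordinates of $\alpha_i$ in the basis $\beta_j$ have absolute value at most $6$. So $N\mu$ is one of these weights exactly when $a_i$ divides $N$.

Choose $c$ so that equality holds in (6) for $N=a_i$. Then $\sum\lambda_j\in Q$, and $m(N\boldsymbol\lambda)\neq0$ for all multiples $N$ of $a_i$. By (6), $m(N\boldsymbol\lambda)=0$ for all other $N$. ∎
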